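# Heights and Discrete Multiple Hilbert Transforms Along Polynomial Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $\ell^p$ norm of the discrete double Hilbert transform along $(t_1,t_2,P(t_1,t_2))$, up to constants depending only on $p$ and the degree. On a box with sides $N_1,N_2$ it is $1+\log\min\{N_1,N_2,\operatorname{ht}(P)\}$. The height $\operatorname{ht}(P)$ measures integer relations among the coefficients, which may lie in any abelian group. We also evaluate the exponential sum with amplitude $1/(t_1t_2)$, with bounded error, for every real polynomial phase. In any number $k$ of parameters, we show that a polynomial mapping with integer coefficients of size at most $M$ has either unbounded multipliers or $\ell^p$ norms $O((\log M)^{k-1})$. This bound is sharp.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$. The discrete Hilbert transform along a polynomial curve has as its multiplier an exponential sum with amplitude $1/t$, which is studied by the circle method. In 1987, Arkhipov and Oskolkov [AO] proved that
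$$\Big|\sum_{1\le|t|\le N}\frac{e(Q(t))}{t}\Big|\le C_d\tag{1.1}$$
for all real polynomials $Q$ of degree at most $d$. Stein and Wainger [SW1] began the $\ell^p$ theory, and in 2006 Ionescu and Wainger [IW] reached the full range $1<p<\infty$. None of the bounds in [AO, IW] depends on the coefficients.

### 1.1. Multi-Parameter Theory

Let $R(N)=\{t\in\mathbb Z^k:1\le|t_i|\le N_i\}$. For a polynomial $P$ with values in an abelian group, put
$$\mathbf H^P_Nf(x)=\sum_{t\in R(N)}\frac{f(x-P(t))}{t_1\cdots t_k}.\tag{1.2}$$
Garaev [G] found that the analogue of (1.1) fails for the phase $xt_1t_2$. Oskolkov [O] described the convergence of this series by continued fractions, a subject going back to Chowla and Wilton [W]. For continuous double Hilbert transforms, Newton polyhedron criteria are due to Carbery, Wainger and Wright [CWW] and to Patel [P]. For ergodic averages, a multi-parameter circle method was developed in [BMSW, HKLMSW].

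Let $P\in\mathbb Z[t_1,t_2]$, and let $\mathcal N$ be the convex hull of the sets $\mathfrak m-\mathbb R_+^2$, where $\mathfrak m$ runs over the exponents of $P$. Kim and Song [KS1] proved that the multipliers of $\mathbf H_N^{(t,P)}$ are uniformly bounded if and only if
$$\text{no vertex of }\mathcal N\text{ has two odd components.}\tag{1.3}$$
They also proved $\ell^p$ boundedness under (1.3). Their constants depend on the coefficients in an unspecified way. In [KS2] they treated monomial mappings for all $k$. They asked there about general mappings, and listed the case $k=2$ and the necessary condition for $\ell^p$ boundedness as open.

We ask how large the norm is, as a function of the coefficients and the box together.

### 1.2. Main Results

Fix $d\ge2$ and let $\Gamma=\{\mathfrak m\in\mathbb Z_{\ge0}^k:1\le m_1+\dots+m_k\le d\}$. We first take $k=2$. An exponent is *odd* if both of its components are odd. A vector $w\in(0,\infty)^2$ is *generic* if the numbers $w\cdot\mathfrak m$, $\mathfrak m\in\Gamma$, are distinct. The size $|v|$ of a vector is its sup norm.

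**Definition 1.1.** Let $P(t)=\sum_{\mathfrak m\in\Gamma}t^{\mathfrak m}c_{\mathfrak m}$, with the $c_{\mathfrak m}$ in a discrete abelian group $\mathbb G$. A *relation* is a vector $v\in\mathbb Z^\Gamma$ with $\sum v_{\mathfrak n}c_{\mathfrak n}=0$. For odd $\mathfrak m$ and generic $w$, a *certificate* for $(\mathfrak m,w)$ is a relation such that
$$v_{\mathfrak m}\ne0,\qquad v_{\mathfrak n}=0\ \text{ whenever }w\cdot\mathfrak n<w\cdot\mathfrak m .$$
With the convention $\min\emptyset=\infty$, the *height* of $P$ is
$$\operatorname{ht}(P)=\max_{\mathfrak m,w}\ \min\{|v|:v\text{ is a certificate for }(\mathfrak m,w)\}.$$

Only the finitely many orderings of $\Gamma$ induced by $w$ matter here.

**Main Theorem 1.** *Let $1<p<\infty$. For all $\mathbb G$ and $P$ as above and all $N_1,N_2\in[1,\infty]$,*
$$\|\mathbf H_N^{(t,P)}\|_{\ell^p(\mathbb Z^2\times\mathbb G)\to\ell^p(\mathbb Z^2\times\mathbb G)}\approx1+\log\min\{N_1,N_2,\operatorname{ht}(P)\},\tag{1.4}$$
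$$1+\sup_{N'\le N}\|\mathbf H_{N'}^{P}\|_{\ell^p(\mathbb G)\to\ell^p(\mathbb G)}\approx1+\log\min\{N_1,N_2,\operatorname{ht}(P)\}.\tag{1.5}$$
*The supremum is over finite boxes. The implied constants depend only on $p$ and $d$.*

For $\mathbb G=\mathbb Z$, finite height is equivalent to (1.3), by Lemma 2.1. The case $p=2$ concerns the exponential sum of [KS1]. Taking $\mathbb G=\mathbb Z^n$ or $\mathbb R$ covers vector polynomials and real coefficients.

**Example 1.1.**

1. Let $P=at_1^2t_2^2+bt_1t_2$. If $a,b$ are nonzero coprime integers, the untruncated norm is comparable to $1+\log\max\{|a|,|b|\}$, even when $a/b$ is close to $1$. If $a/b$ is irrational, the norm is infinite although (1.3) holds.
2. The polynomial $at_1^4t_2^4+bt_1^2t_2^2+(a+b)t_1t_2$ has height $1$. Its norm is therefore bounded independently of $a,b\in\mathbb R$.

We next evaluate the sum at each single frequency. For $\alpha\in\mathbb R^\Gamma$, put
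$$Q_\alpha(t)=\sum_{\mathfrak m}\alpha_{\mathfrak m}t^{\mathfrak m},\qquad H_N(\alpha)=\sum_{t\in R(N)}\frac{e(Q_\alpha(t))}{t_1\cdots t_k},\qquad S(a/q)=\frac1{q^k}\sum_{t\in\{1,\dots,q\}^k}e(Q_{a/q}(t)).$$
Let $\mathcal A(\alpha)$ be the set of $a/q\in\mathbb Q^\Gamma$, in lowest terms, with $|\alpha-a/q|\le1/(4q^2)$. For $k=2$ and $\beta\in\mathbb R^\Gamma$, consider the polygon
$$\Omega_N(\beta)=\{y\in\mathbb R^2:0\le y_i\le\log N_i,\ \ |\beta_{\mathfrak m}|e^{y\cdot\mathfrak m}\le1\text{ for all }\mathfrak m\}.$$
For a primitive odd $\mathfrak p\in\Gamma$, let $\mathbb F_{\mathfrak p}$ be its possibly empty edge on which $\max_r|\beta_{r\mathfrak p}|e^{ry\cdot\mathfrak p}=1$. Let $L_{\mathfrak p}(\beta,N)$ be the Euclidean length of $\mathbb F_{\mathfrak p}$ divided by that of $\mathfrak p$. Finally, put
$$h_{\mathfrak p}(\beta)=\mathrm{p.v.}\int_{\mathbb R}e\Big(\sum_r\beta_{r\mathfrak p}u^r\Big)\frac{du}u .$$

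**Main Theorem 2.** *Let $k=2$. Uniformly in $\alpha\in\mathbb R^\Gamma$ and $N\in[1,\infty)^2$,*
$$H_N(\alpha)=2\sum_{a/q\in\mathcal A(\alpha)}S(a/q)\sum_{\mathfrak p}L_{\mathfrak p}(\alpha-a/q,N)\,h_{\mathfrak p}(\alpha-a/q)+O_d(1).\tag{1.6}$$

**Remark 1.1.** For the phase $xt_1t_2$, each term of (1.6) equals $2\pi i\,q^{-1}\operatorname{sgn}(x-a/q)\log(1/|x-a/q|)$ once $N$ is large. This is a series of the kind found in [W, O].

In general, $h_{\mathfrak p}(\beta)\neq0$ requires $\beta_{\mathfrak m}\ne0$ for an odd multiple $\mathfrak m$ of $\mathfrak p$, and then $L_{\mathfrak p}\le\log(1/|\beta_{\mathfrak m}|)$. So (1.6) and (4.1) below show that $\sup_N|H_N(\alpha)|<\infty$ unless some odd exponent has a Liouville number as its coefficient.

**Main Theorem 3.** *Let $k\ge2$ and $M\ge2$. Let $P:\mathbb Z^k\to\mathbb Z^D$ have degree at most $d$ and integer coefficients of size at most $M$. If the multipliers of $\mathbf H^P_N$ are bounded uniformly in $N$, then*
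$$\sup_N\|\mathbf H_N^P\|_{\ell^p\to\ell^p}\le C_{p,k,d,D}\,(\log M)^{k-1}\qquad(1<p<\infty).$$
*This order is attained by $P=M(t_1\cdots t_k)^2+t_1\cdots t_k$.*

**Remark 1.2.** For $k\ge3$ we obtain the extremal order in $M$. We do not obtain a formula like (1.4) for each individual mapping.

**Organization.** Section 2 relates the height to the Newton polyhedron and collects known results. Section 3 sets up the circle method. Section 4 proves Main Theorem 2. Section 5 introduces a compression of scales, which gives the $\ell^2$ bound of Main Theorem 3. Section 6 proves the $\ell^p$ upper bounds, and Section 7 proves the lower bounds.

**Notation.** The symbols $\lesssim$, $\approx$ and $O(\cdot)$ are uniform in coefficients, frequencies and truncations. The constants $C,c$ may change from line to line, and $A,A_0,A_1,\dots$ are sufficiently large constants. The number $\delta>0$ depends only on $k,d$ and may be decreased finitely many times. We write $\|x\|_{\mathbb T}$ for the distance from $x$ to $\mathbb Z$. We fix a smooth even function $\varphi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

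## 2. Newton Polyhedron, Height and Dyadic Decomposition

### 2.1. Newton Polyhedron

**Lemma 2.1.** *For $P\in\mathbb Z[t_1,t_2]$, the height is finite if and only if (1.3) holds. In that case $\operatorname{ht}(P)\le\max\{1,\max_{\mathfrak m}|c_{\mathfrak m}|\}$.*

*Proof.* If $c_{\mathfrak m}=0$, the unit vector $\mathbf e_{\mathfrak m}$ is a certificate. If $c_{\mathfrak m}\neq0$, a certificate exists exactly when $c_{\mathfrak n}\ne0$ for some $\mathfrak n$ with $w\cdot\mathfrak n>w\cdot\mathfrak m$, and then $c_{\mathfrak n}\mathbf e_{\mathfrak m}-c_{\mathfrak m}\mathbf e_{\mathfrak n}$ is one. The exponents of $P$ which maximize $w\cdot\mathfrak n$ for some generic $w$ are the vertices of $\mathcal N$. ∎

### 2.2. One-Parameter Results

For $\mathcal R\subset\mathbb Z^D$, put $\mathcal R^\perp=\{\theta\in\mathbb R^D:v\cdot\theta\in\mathbb Z\text{ for all }v\in\mathcal R\}$. A $\mathbb Z^D$-periodic function $F$ on $\mathcal R^\perp$ is a Fourier multiplier on the group $\mathbb Z^D/\langle\mathcal R\rangle$. We write $\|F\|_p$ for its $\ell^p$ operator norm.

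We use *transference* [CW]: pushing a summable kernel forward by a homomorphism of discrete abelian groups does not increase its convolution norm on $\ell^p$. The norm is preserved if the homomorphism is injective.

**Theorem 2.1** ([IW, Theorem 1.1]). *For $k=1$, the $\ell^p$ norm of $\mathbf H_N^P$ is bounded in terms of $p\in(1,\infty)$ and $d$ alone.*

A sharp truncation differs from a smooth one by a kernel of bounded $\ell^1$ norm, and transference allows any group $\mathbb G$. Freezing all variables except $t_{i_0}$ gives
$$\|\mathbf H_N^P\|_{\ell^p\to\ell^p}\lesssim\prod_{i\ne i_0}\log(2N_i).\tag{2.1}$$

**Theorem 2.2** ([IW, Theorem 1.5]). *Let $\varepsilon>0$ and let $s$ be large. There is a $\mathbb Z$-periodic set $\mathcal F\subset\mathbb Q$ with the following properties.*

- *It contains all fractions with denominator at most $2^s$, and all its reduced denominators are at most $\exp(2^{\varepsilon s})$.*
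- *Suppose that $f$ is supported in $|x|\le\frac12\exp(-2^{2\varepsilon s})$ and is an $L^r(\mathbb R)$ multiplier of norm at most $C_r$ for each $1<r<\infty$. Then $\sum_{b\in\mathcal F}f(x-b)$ is an $\ell^p(\mathbb Z)$ multiplier of norm $O(s^{2/\varepsilon})$. The constant depends only on $p$, $\varepsilon$ and the $C_r$.*

### 2.3. Dyadic Decomposition

Write $N_i=\nu_i2^{n_i}$ with $1\le\nu_i<2$. All estimates will be uniform in $\nu$. Put $\Delta_j=\{x:\nu_i2^{j_i-1}<|x_i|\le\nu_i2^{j_i}\}$ and
$$E_j(\alpha)=\sum_{t\in\Delta_j\cap\mathbb Z^k}\frac{e(Q_\alpha(t))}{t_1\cdots t_k},\qquad I_j(\beta)=\int_{\Delta_j}\frac{e(Q_\beta(x))}{x_1\cdots x_k}\,dx,\qquad\|\beta\|_j=\max_{\mathfrak m}2^{j\cdot\mathfrak m}|\beta_{\mathfrak m}|.$$
Let $[a,n]=\{j\in\mathbb Z^k:a\le j_i\le n_i\}$. Then $H_N=\sum_{j\in[0,n]}E_j$.

The standard Gauss sum and van der Corput estimates [SW2, SW3] say that, for $a/q$ in lowest terms,
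$$|S(a/q)|\lesssim q^{-\delta},\qquad|I_j(\beta)|\lesssim\min\{1,\|\beta\|_j^{-\delta}\}.\tag{2.2}$$
Let $\lambda_j=\max_{m_1\ge1}2^{j\cdot\mathfrak m}|\beta_{\mathfrak m}|$. This at least doubles when $j_1$ increases by one. Also $I_j(\beta)=0$ if $Q_\beta$ is even in some variable. Therefore
$$|I_j(\beta)|\lesssim\min\{\lambda_j,\lambda_j^{-\delta}\},\qquad\sum_{j_1}\min\{\lambda_j,\lambda_j^{-\delta}\}^{1/2}\lesssim1.\tag{2.3}$$
If $\beta'_{\mathfrak m}=\beta_{\mathfrak m}(1+O(2^{-\rho}))$ for all $\mathfrak m$, and $\rho$ is large, then
$$|I_j(\beta')-I_j(\beta)|\lesssim\min\{2^{-\rho}\|\beta\|_j,\|\beta\|_j^{-\delta}\}\lesssim2^{-\delta\rho/2}.\tag{2.4}$$

## 3. Multi-Parameter Circle Method

### 3.1. Weyl Sum and Arc Estimates

**Lemma 3.1.** *There is $C$ such that, if $s$ is large, $\min_ij_i\ge Cs$ and $|E_j(\alpha)|\ge2^{-s}$, then $\|\alpha-a/q\|_j\le2^{Cs}$ for some $a/q$ with $q\le2^{Cs}$.*

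*Proof.* We follow [GT2, Section 2]. Two facts about $g(t)=\sum_{n\le d}g_nt^n$ are needed [GT1, Proposition 4.3 and Lemma 4.5]. Let $X\ge\eta^{-C}$ with $\eta$ small.

- If the sum of $e(g(t))$ over an interval in $[-X,X]$ has modulus at least $\eta X$, then some $q\le\eta^{-C}$ satisfies $\|qg_n\|_{\mathbb T}\le\eta^{-C}X^{-n}$ for $n\ge1$.
- If $\|g(t)\|_{\mathbb T}\le\epsilon\le\eta^C$ for $\eta X$ integers in $[-X,X]$, then some $q\le\eta^{-C}$ satisfies $\|qg_n\|_{\mathbb T}\le\eta^{-C}\epsilon X^{-n}$ for $n\ge0$.

Fix $i$. The sum in $t_i$ is large for a proportion $2^{-Cs}$ of the values of the other variables. Apply partial summation and the first fact, and pigeonhole $q$. For $m\ge1$, the coefficient of $t_i^m$ in $qQ_\alpha$ is then within $2^{Cs-mj_i}$ of an integer, for a proportion $2^{-Cs}$ of those values.

This coefficient is a polynomial in the other variables. Apply the second fact to them one at a time, pigeonholing the denominator each time. This treats every $\mathfrak m$ with $m_i\ge1$. Finally, multiply the denominators obtained. ∎

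Splitting into residue classes modulo $q$ and comparing sums with integrals gives
$$E_j(a/q+\beta)=S(a/q)I_j(\beta)+O\big(q(1+\|\beta\|_j)2^{-\min_ij_i}\big).\tag{3.1}$$

**Proposition 3.1.** *Let $\rho$ be large and $\min_ij_i\ge\rho$.*

(a) *If $\alpha=a/q+\beta$ with $q\le2^{\rho/8}$ and $|\beta|\le2^{-\rho/4}$, then $E_j(\alpha)=S(a/q)I_j(\beta)+O(2^{-\delta\rho})$.*

(b) *If $|\alpha-a/q|>2^{-\rho/2}$ whenever $q\le2^{\rho/8}$, then $E_j(\alpha)=O(2^{-\delta\rho})$.*

*Proof.* By Lemma 3.1, either $|E_j(\alpha)|\le2^{-\delta\rho}$, or $\|\alpha-a'/q'\|_j\le2^{\rho/16}$ for some $q'\le2^{\rho/16}$. This proves (b).

In (a), use (3.1) if $\|\beta\|_j\le2^{\rho/2}$. Otherwise $I_j(\beta)$ is small by (2.2). So is $E_j(\alpha)$, because the second alternative would give $|a/q-a'/q'|<1/(qq')$, hence $a'/q'=a/q$ and $\|\beta\|_j\le2^{\rho/16}$. ∎

### 3.2. Sketch of the Estimates

The error in Proposition 3.1 decays only in the smallest index. For $k=2$, we sum it by showing that all slices $t_2=\text{const}$ are large at essentially the same scales of $t_1$.

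For general $k$ we argue differently. Up to small errors, the sum is a piecewise polynomial function of the logarithms of the sides $N_i$ and of certain Diophantine distances. A bounded polynomial is nearly constant. So if the multipliers are bounded, we may shrink all these logarithms to $O(\log M)$ almost without changing the sum, and then apply (2.1).

## 4. Double Arc Estimate and Asymptotic Formula

In this section $k=2$. If two distinct fractions in $\mathcal A(\alpha)$ have denominators $q\le q'$, then $1/(qq')\le1/(2q^2)$, so $q'\ge2q$. Thus, for $c>0$ and $X\ge1$,
$$\sum_{a/q\in\mathcal A(\alpha),\ q\ge X}q^{-c}\lesssim_cX^{-c}.\tag{4.1}$$

### 4.1. Double Arc Estimate

Put $W_j(\alpha)=\sum_{a/q\in\mathcal A(\alpha)}S(a/q)I_j(\alpha-a/q)$.

**Proposition 4.1.** *We have $\sum_{j\in\mathbb Z_{\ge0}^2}|E_j(\alpha)-W_j(\alpha)|\lesssim1$.*

The idea of comparing rational approximations on different slices comes from the double arc method of [KS1, Section 6], where the phase is linear in $t_1$.

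*Proof.* We begin with sums $E_i(g)$ in one variable, where $g\in\mathbb R^d$. Suppose that $s$ is large, $i\ge C_1s$ and $|E_i(g)|\ge2^{-s}$. Lemma 3.1, (3.1) and (2.3) give a fraction with
$$q\le2^{Cs},\qquad2^{-2s}\le\|g-a/q\|_i\le2^{Cs}.\tag{4.2}$$
If $C_1$ is large, this fraction is the same for all such $i$. These $i$ therefore lie in an interval of length $O(s)$. Hence $\#\{i\ge0:|E_i(g)|\ge2^{-s}\}\lesssim s$, and
$$\sum_i|E_i(g)|\lesssim1,\qquad\sum_{i:\,|E_i(g)|<2^{-s}}|E_i(g)|\lesssim s2^{-s}.\tag{4.3}$$
Also $\sum_{j_1}|W_j|^{1/2}\lesssim1$, by (2.2), (2.3) and (4.1). These bounds dispose of bounded $j_2$. By symmetry, it remains to prove for large $j_2=l$ that
$$\sum_{j_1\ge l}|E_j-W_j|\lesssim2^{-cl}.\tag{4.4}$$

Each term of (4.4) is $O(2^{-cl})$. Indeed, the fractions with $q>2^{l/8}$ or $|\alpha-a/q|>2^{-l/3}$ contribute $O(2^{-cl})$ to $W_j$, by (2.2) and (4.1). At most one rational point has $q\le2^{l/8}$ and $|\alpha-a/q|\le2^{-l/3}$. If it exists, it lies in $\mathcal A(\alpha)$ and Proposition 3.1(a) applies. Otherwise Proposition 3.1(b) applies.

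For an integer $t_2$ in the $l$-th dyadic block, let $g(t_2)\in\mathbb R^d$ list the nonconstant coefficients of $Q_\alpha(\cdot,t_2)$. Put
$$U(t_2)=\{i\ge Al:|E_i(g(t_2))|\ge2^{-l}\}.$$
Each $U(t_2)$ lies in an interval of length $O(l)$. We claim that
$$\#\bigcup_{t_2}U(t_2)\lesssim l.\tag{4.5}$$

*Proof of (4.5).* We may assume that more than $d$ of the sets are nonempty. Let $\tau_1,\dots,\tau_d$ be values of $t_2$ whose sets have the largest maxima, and let $i^*$ be the least of these maxima. By (4.2), each $g(\tau_r)$ is within $2^{Cl}$, in the norm $\|\cdot\|_{i^*}$, of a fraction with denominator at most $2^{Cl}$.

The function $g$ is a polynomial of degree less than $d$. By Lagrange interpolation, every $t_2$ in the block satisfies
$$\|g(t_2)-b\|_{i^*}\le2^{C'l}$$
for some fraction $b$ with denominator at most $2^{C'l}$. Here $C'$ does not depend on $A$.

Now let $t_2\notin\{\tau_1,\dots,\tau_d\}$ and $i\in U(t_2)$, so that $Al\le i\le i^*$. For large $A$, the fraction in (4.2) must be $b$. Thus $2^{-2l}\le\|g(t_2)-b\|_i\le2^{i-i^*+C'l}$, and so $i^*-(C'+2)l\le i\le i^*$. This proves (4.5).

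Let $U$ be the union of $[0,Al]$ and all the sets $U(t_2)$. The indices $j_1\in U$ contribute $O(l2^{-cl})$ to (4.4). By (4.3), $\sum_{j_1\notin U}|E_j|\lesssim l2^{-l}$. It follows that $|W_j|\lesssim2^{-cl}$ off $U$, and hence
$$\sum_{j_1\notin U}|W_j|\lesssim2^{-cl/2}\sum_{j_1}|W_j|^{1/2}\lesssim2^{-cl/2}.$$
This proves (4.4). ∎

### 4.2. Continuous Case

**Proposition 4.2.** *We have $h_{\mathfrak p}(\beta)=O(1)$ and*
$$\sum_{j\in[0,n]}I_j(\beta)=2\sum_{\mathfrak p}L_{\mathfrak p}(\beta,N)h_{\mathfrak p}(\beta)+O(1).$$

*Proof.* The first assertion is (2.3) in one variable. Put $X_{\mathfrak m}=2^{j\cdot\mathfrak m}|\beta_{\mathfrak m}|$, and let $\chi_{\mathfrak m}(j)$ be the indicator of $X_{\mathfrak m}\le1$. Then $I_j=\sum_{\Theta\subset\Gamma}I_j^\Theta$, where
$$I_j^\Theta=\prod_{\mathfrak m\notin\Theta}\chi_{\mathfrak m}(j)\int_{\Delta_j}\prod_{\mathfrak m\in\Theta}\big(e(\beta_{\mathfrak m}x^{\mathfrak m})-\chi_{\mathfrak m}(j)\big)\frac{dx}{x_1x_2}.$$
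For each $\mathfrak m\in\Theta$ we have $|I_j^\Theta|\lesssim\min\{X_{\mathfrak m},X_{\mathfrak m}^{-\delta}\}$. This is immediate if $X_{\mathfrak m}\le1$. Otherwise it follows by expanding the product and using (2.2). Therefore $\sum_j|I_j^\Theta|\lesssim1$ if $\Theta$ contains two independent vectors. Also $I_j^\emptyset=0$.

The sets $\Theta$ consisting of multiples of one primitive vector $\mathfrak p$ contribute
$$I_j(\beta^{\mathfrak p})\prod_{\mathfrak m\notin\mathbb N\mathfrak p}\chi_{\mathfrak m}(j),$$
where $\beta^{\mathfrak p}$ keeps only the coordinates $\beta_{r\mathfrak p}$. This vanishes unless $\mathfrak p$ is odd and $\beta^{\mathfrak p}\ne0$, so assume both.

By scaling, $I_j(\beta^{\mathfrak p})=G(j\cdot\mathfrak p)$ for a function $G$ on $\mathbb Z$. It satisfies $|G(u)|\lesssim2^{-\delta|u-u_0|}$, where $u_0$ is defined by $\max_r|\beta_{r\mathfrak p}|2^{ru_0}=1$. The sides of the box and the lines bounding the other constraints are transversal to the lines $j\cdot\mathfrak p=u$. Therefore
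$$\#\{j\in[0,n]:j\cdot\mathfrak p=u,\ \chi_{\mathfrak m}(j)=1\text{ for }\mathfrak m\notin\mathbb N\mathfrak p\}=\frac{L_{\mathfrak p}}{\log2}+O(1+|u-u_0|).$$

It remains to compute $\sum_uG(u)$. Put $f(u)=\sum_r\beta_{r\mathfrak p}u^r$ and $F(v)=2e(f(2^v))-2e(f(-2^v))$. In the coordinates $y_i=\log_2|x_i|$, the block $\Delta_j$ becomes a unit square. So
$$G(u)=(\log2)^2\int F(v)\,\omega(v-u)\,dv,$$
where $\omega$ is the image of a fixed unit square under $y\mapsto y\cdot\mathfrak p$. Since $\mathfrak p$ is primitive, $\sum_{u\in\mathbb Z}\omega(v-u)=1$. Hence $\sum_uG(u)=(\log2)^2\int F=2(\log2)\,h_{\mathfrak p}$, and the formula follows. ∎

Propositions 4.1 and 4.2, with (2.2) and (4.1), prove **Main Theorem 2**.

### 4.3. Finite Height

**Proposition 4.3.** *Suppose that $\operatorname{ht}(P)<\infty$, and put $M=\max\{2,\operatorname{ht}(P)\}$. Let $\mathcal R_0$ be the set of all certificates of size at most $M$. Then $|H_N(\alpha)|\lesssim\log M$ for all $N$ and all $\alpha\in\mathcal R_0^\perp$.*

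*Proof.* Let $\beta=\alpha-a/q$ with $a/q\in\mathcal A(\alpha)$. By (1.6), (2.2) and (4.1), it suffices to prove that $L_{\mathfrak p}|h_{\mathfrak p}|\lesssim\log(qM)$.

If $|\beta|\ge(|\Gamma|Mq)^{-1}$, then $\min\{y_1,y_2\}\le\log(|\Gamma|Mq)$ on $\Omega_N(\beta)$. So $L_{\mathfrak p}\lesssim\log(qM)$.

Otherwise, for $v\in\mathcal R_0$, the number $v\cdot\beta\in q^{-1}\mathbb Z$ has modulus less than $1/q$, so it is zero. Assume that $L=L_{\mathfrak p}>0$, and consider a nonzero difference $\mathfrak v$ of two elements of $\Gamma$. If $\mathfrak v$ is parallel to $\mathfrak p$, then $|y\cdot\mathfrak v|\ge y\cdot\mathfrak p\ge L$ on $\mathbb F_{\mathfrak p}$. If not, $y\cdot\mathfrak v$ varies by at least $L$ along $\mathbb F_{\mathfrak p}$. Hence some $y\in\mathbb F_{\mathfrak p}$ has $|y\cdot\mathfrak v|\ge cL$ for all these $\mathfrak v$.

This $y$ is generic. For odd $\mathfrak m$, a certificate for $(\mathfrak m,y)$ gives
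$$|\beta_{\mathfrak m}|e^{y\cdot\mathfrak m}\le M\sum_{y\cdot\mathfrak n>y\cdot\mathfrak m}|\beta_{\mathfrak n}|e^{y\cdot\mathfrak m}\le|\Gamma|Me^{-cL}=:\tau .$$
Rescale $u$ by $e^{y\cdot\mathfrak p}$ in the definition of $h_{\mathfrak p}$. The largest coefficient of the phase now has modulus $1$, and those of odd powers have modulus at most $\tau$. The $i$-th dyadic piece of the integral is $O(\min\{\tau2^{d|i|},2^{-\delta|i|}\})$. Thus $|h_{\mathfrak p}|\lesssim\min\{1,\tau\}^c$, and $L|h_{\mathfrak p}|\lesssim\log M$. ∎

## 5. Compression of Scales

Now let $k$ be arbitrary. In order to freeze variables later, we work with signed sums of several mappings.

**Definition 5.1.** A *system of size* $M\ge2$ consists of:

- a finite set $\Sigma$ and signs $\epsilon_\sigma$, $\sigma\in\Sigma$;
- mappings $P_\sigma(t)=P_\sigma(0)+\sum_{\mathfrak m\in\Gamma}v_{\sigma,\mathfrak m}t^{\mathfrak m}$ whose coefficients lie in $\mathbb Z^D$ and have size at most $M$;
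- a set $\mathcal R_0\subset\mathbb Z^D$ of vectors of size at most $M$.

Put $\mathcal T=\mathcal R_0^\perp$ and $\alpha_\sigma(\theta)=(v_{\sigma,\mathfrak m}\cdot\theta)_{\mathfrak m}$. For $\theta\in\mathcal T$ and a finite box $J\subset\mathbb Z_{\ge0}^k$, let
$$\mathcal H(\theta,J)=\sum_\sigma\epsilon_\sigma e(\theta\cdot P_\sigma(0))\sum_{j\in J}E_j(\alpha_\sigma(\theta)).$$
The system is *bounded* if $K=\sup_{\theta,J,\nu}|\mathcal H(\theta,J)|<\infty$.

By inclusion and exclusion, it is enough to consider $J=[0,n]$ here and in the next theorem. Constants may now depend on $D$ and $|\Sigma|$.

**Theorem 5.1.** *A bounded system satisfies $\|\mathcal H(\cdot,J)\|_p\lesssim(\log M)^{k-1}$ for $1<p<\infty$.*

We prove the case $p=2$ in this section and the general case in Section 6.

### 5.1. Patterns and Types

Write $\beta_{\mathfrak m}=2^{-u_{\mathfrak m}}\gamma_{\mathfrak m}$, where $\frac12\le|\gamma_{\mathfrak m}|\le2$ and $u_{\mathfrak m}\in\mathbb Z\cup\{\infty\}$. Let $s\ge1$ be an integer. We say that $j$ has *pattern* $r\in\{-\infty,-s,\dots,s\}^\Gamma$ if
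$$j\cdot\mathfrak m-u_{\mathfrak m}=r_{\mathfrak m}\ \text{ when }r_{\mathfrak m}\text{ is finite},\qquad j\cdot\mathfrak m-u_{\mathfrak m}<-s\ \text{ when }r_{\mathfrak m}=-\infty .$$
Let $\mathcal N_s(r,u,J)$ count the $j\in J$ with pattern $r$. Put $2^r\gamma=(2^{r_{\mathfrak m}}\gamma_{\mathfrak m})_{\mathfrak m}$.

**Lemma 5.1.** *Suppose that each side of $J$ has at most $y$ points. Then $\mathcal N_s(r,u,J)\le y^{k-1}$ for $r\not\equiv-\infty$, and*
$$\sum_{j\in J}I_j(\beta)=\sum_{r\not\equiv-\infty}\mathcal N_s(r,u,J)\,I_0(2^r\gamma)+O(y^{k-1}2^{-\delta s}).$$

*Proof.* A finite entry of $r$ imposes a linear equation on $j$, which gives the first claim.

If $j$ has pattern $r$, then $2^r\gamma$ arises from $(2^{j\cdot\mathfrak m}\beta_{\mathfrak m})$ by deleting entries of size at most $2^{-s}$. So $I_j(\beta)-I_0(2^r\gamma)=O(2^{-s})$, and both terms are $O(\min\{\lambda_j,\lambda_j^{-\delta}\})$. If $j$ has no pattern, then $\|\beta\|_j\ge2^s$ and $I_j(\beta)=O(2^{-\delta s})$. Take geometric means, sum in $j_1$ by (2.3), and note that $I_0(0)=0$. ∎

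We use the quasi-polynomiality of vector partition functions [St, BV] in the following form. Let $\mathsf A$ be an integer matrix for which the sets $\{x\in\mathbb R^k:\mathsf Ax\le b\}$ are bounded. Then there are finitely many integer linear forms in $b$, and a modulus $q_0$, with this property: once the signs $(+,0,-)$ of the forms and the class of $b$ modulo $q_0$ are prescribed, $\#\{j\in\mathbb Z^k:\mathsf Aj\le b\}$ is a polynomial in $b$ of degree at most $k$.

The counts $\mathcal N_s$ in at most $k$ variables involve only finitely many matrices. We fix a common modulus $q_0$, and a common bound $\kappa\ge2$ for the $\ell^1$ norms of the coefficient vectors of the forms. From now on, a *form* means an integer linear form whose coefficients have $\ell^1$ norm at most $\kappa$.

**Definition 5.2.** For integer vectors $z,z'$ and $\Lambda\ge1$, write $z\sim_\Lambda z'$ if $z\equiv z'\pmod{q_0}$ and, for every form $\ell$, the numbers $\ell(z)$ and $\ell(z')$ are equal, or both greater than $\Lambda$, or both less than $-\Lambda$. This is an equivalence relation, and we call its classes $\Lambda$-*types*.

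**Lemma 5.2.**

(a) *Suppose that each coordinate of $\tilde z$ is a fixed integer of size at most $B$, possibly plus one coordinate of $z$. Then $z\sim_\Lambda z'$ implies $\tilde z\sim_{\Lambda-\kappa B}\tilde z'$.*

(b) *Suppose that the $n_i$ and the finite $u_{\mathfrak m}$ depend on $z$ as in (a), and that $B,a,s\lesssim\rho$. If $\Lambda\ge A\rho$, then $\mathcal N_s(r,u,[a,n])$ is a polynomial in $z$ of degree at most $k$ on each $\Lambda$-type.*

*In (c) and (d) the dimension of $z$ is bounded.*

(c) *Each $\Lambda$-type contains a vector of size $O(\Lambda)$.*

(d) *There is $A_0$ with the following property. Let $z\sim_{A_0\Lambda}z'$ and $|z|,|z'|\le y\le Y$, with $y\in\mathbb N$. Let $\pi$ be a polynomial of degree at most $k$ with $|\pi(x)|\le K'$ whenever $x\sim_\Lambda z$ and $|x|\le Y$. Then $|\pi(z)-\pi(z')|\lesssim K'y/Y$.*

*Proof.* A form in $\tilde z$ is a form in $z$ plus a constant of size at most $\kappa B$. This gives (a). Likewise, the signs and residues which govern the count in (b) are constant on a type.

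(c) The type of $z$ is the intersection of $z+q_0\mathbb Z^m$ with a pointed polyhedron, defined by bounded integer coefficients and right sides $O(\Lambda)$. By Cramer's rule, its vertices have size $O(\Lambda)$. Its recession cone is generated by boundedly many bounded vectors $e_i\in q_0\mathbb Z^m$. Write $z=x+\sum c_ie_i$, with $c_i\ge0$ and $x$ in the convex hull of the vertices. Then $z-\sum\lfloor c_i\rfloor e_i$ is the required vector.

(d) There are boundedly many forms. So there is $\Lambda'\in[\Lambda,A_0\Lambda]$ such that no $|\ell(z)|$ lies in $(\Lambda',A\Lambda']$. Call $\ell$ *small* if $|\ell(z)|\le\Lambda'$, and *large* otherwise. Small forms agree at $z$ and $z'$.

Projecting $z$ onto the common kernel of the small forms moves it by $O(\Lambda')$, and so preserves the signs of the large forms. Only finitely many sign configurations exist. Hence there is a bounded $e_*\in q_0\mathbb Z^m$ at which the small forms vanish and each large form has the same strict sign as at $z$.

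For integers $0\le a\le b$, it follows that
$$x(a,b)=z+a(z'-z)+2\kappa y\,b\,e_*\sim_\Lambda z .$$
We may assume that $Y/y$ is large. The polynomial $\pi(x(a,b))$ is bounded by $K'$ for integers $0\le a\le b\le cY/y$. Interpolation on a grid of mesh comparable to $Y/y$ shows that its nonconstant coefficients are $O(K'y/Y)$. Now compare its values at $(0,0)$ and $(1,0)$. ∎

### 5.2. Deformation of Frequencies

Put $C_0=d+3$. Let $\theta\in\mathbb R^D$, and let $\mathcal V$ be a finite family of integer vectors of size at most $2^{C_0\rho}$. For each $v\in\mathcal V$, write
$$v\cdot\theta=p_v+\beta_v,\qquad p_v\in\mathbb Z,\quad|\beta_v|\le1.$$
When $\beta_v\ne0$, choose an integer *scale* $u_v$ with $2^{-C_0\rho}\le2^{u_v}|\beta_v|\le2^{C_0\rho}$.

**Lemma 5.3.** *Let $\rho$ be large.*

(a) *There are at most $D$ of the scales such that every $u_v$ is within $O(\rho)$ of one of them or of $0$.*

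(b) *If $u'\sim_\Lambda u$ with $\Lambda\ge A\rho$, then there is $\theta'$ such that*
$$|\theta'-\theta|\lesssim2^{-2C_0\rho},\qquad v\cdot\theta'=p_v+2^{u_v-u'_v}\beta_v\,(1+O(2^{-\rho}))\quad(v\in\mathcal V).\tag{5.1}$$
*When $\beta_v=0$, this means that $v\cdot\theta'=p_v$.*

*Proof.* Order $\mathcal V$ by increasing $|\beta_v|$, and select each vector which is not in the span of the earlier ones. Call the selected vectors $v_i$, and write $\beta_i=\beta_{v_i}$ and $u_i=u_{v_i}$.

Each $v\in\mathcal V$ equals $\sum c_iv_i$, where $c_i=0$ unless $|\beta_i|\le|\beta_v|$. By Cramer's rule, the $c_i$ have size and common denominator at most $2^{C\rho}$. The number $\beta_v-\sum c_i\beta_i$ is a rational with this denominator. Therefore
$$\beta_v=\sum c_i\beta_i\qquad\text{if }|\beta_v|\le2^{-3C\rho}.\tag{5.2}$$
In that case $|\beta_v|$ is within a factor $2^{O(\rho)}$ of the largest $|\beta_i|$ which occurs. This proves (a).

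For (b), put $w_v=u_v'-u_v$ and $\beta_v'=2^{-w_v}\beta_v$, with $\beta'_v=0$ if $\beta_v=0$. If $w_v\ne0$, then $u_v,u_v'>\Lambda$, so $|\beta_v|,|\beta_v'|\le2^{C_0\rho-\Lambda}$. We can therefore solve
$$v_i\cdot(\theta'-\theta)=\beta_i'-\beta_i\qquad\text{with }|\theta'-\theta|\le2^{C\rho-\Lambda}.$$
If $\beta_v=0$, then all the $\beta_i$ which occur are zero, and $v\cdot\theta'=p_v$. Otherwise
$$v\cdot\theta'-p_v-\beta_v'=\sum c_i\big(\beta_i'-2^{-w_v}\beta_i\big).$$
This is immediate if $w_v=0$, and follows from (5.2) if $w_v\ne0$.

The terms with $\beta_i=0$ or $w_{v_i}=w_v$ vanish. In every other term with $c_i\ne0$, both $u_i-u_v$ and $u_i'-u_v'$ exceed $\Lambda$. Such a term is $O(2^{C\rho-\Lambda}|\beta_v'|)$, which proves (5.1). ∎

### 5.3. Compression

**Proposition 5.1.** *There is $\epsilon_0>0$ such that the following holds for any constant $A_1$, if $A$ is large. Consider a bounded system and an integer $\rho_0\ge A\log M$. Let $a\in\{0,\rho_0\}$, $\theta\in\mathcal T$ and $n\in\mathbb Z_{\ge0}^k$. Let $\mathcal V$ be a family with*
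$$|v|\le2^{2\rho_0},\qquad|\beta_v|\le\tfrac12,\qquad2^{-2\rho_0}\le2^{u_v}|\beta_v|\le2^{2\rho_0}\ \text{ when }\beta_v\neq0 .$$
*Then there are $(u',n')\sim_{A_1\rho_0}(u,n)$ of size $O(\rho_0)$, and $\theta'\in\mathcal T$ satisfying (5.1) with $\rho=\rho_0$, such that*
$$|\mathcal H(\theta,[a,n])-\mathcal H(\theta',[a,n'])|\lesssim(K+1)2^{-\epsilon_0\rho_0}.$$

*Proof.* It suffices to carry out one step. Given $\rho\ge\rho_0$ with $|n|\le2^{\epsilon_0\rho}$, and a family as in Section 5.2, we prove the conclusion with $\rho$ in place of $\rho_0$. After this step $|n'|\le C\rho\le2^{\epsilon_0(\rho-1)}$. We can thus start from a very large $\rho$ and lower it by one at a time. The errors, including those in (5.1), form geometric series. In particular, the family stays admissible for Lemma 5.3.

For this step, add to $\mathcal V$ all integer vectors of size at most $2^{C_0\rho}$, taking $p_v$ to be a nearest integer. Let $z$ consist of $n$ and the scales selected in Lemma 5.3(a). Put $\Lambda=A_2\rho$.

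For $z'\sim_\Lambda z$, shift each $u_v$ by the same amount as its selected scale, and leave it fixed if it is attached to $0$. Lemma 5.2(a) gives $(u',n')\sim_{\Lambda/2}(u,n)$, and Lemma 5.3(b) gives a frequency $\theta(z')$. We take $\theta(z)=\theta$. The vectors in $\mathcal R_0$ have $\beta_v=0$, so $\theta(z')\in\mathcal T$.

We claim that there is a polynomial $\pi$ of degree at most $k$ such that
$$\mathcal H(\theta(z'),[a,n'])=\pi(z')+O\big((\rho+|n'|)^k2^{-\delta\rho}\big)\qquad(z'\sim_\Lambda z).\tag{5.3}$$

*Proof of (5.3).* Split the sum according to $\sigma$ and the set $Z=\{i:j_i>\rho\}$, and freeze the variables $t_i$ with $i\notin Z$. Their range does not depend on $z'$. Their total weight is $O(\rho^{k-|Z|})$.

The phase is now a polynomial in the remaining variables. Its coefficients are $v_{\mathfrak m}\cdot\theta(z')$, for integer vectors $v_{\mathfrak m}$ of size at most $2^{(d+2)\rho}$. Each coefficient, including the constant one, is within $2^{-\rho}$ of its value at $\theta$. This settles the case $Z=\emptyset$. Otherwise, let $\alpha$ be the vector of nonconstant coefficients at $\theta$.

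If $\alpha$ is farther than $2^{-\rho/3}$ from every fraction with $q\le2^{\rho/8}$, then Proposition 3.1(b) applies for every $z'$.

In the remaining case $\alpha=b+\beta$, where $b$ has denominator $q\le2^{\rho/8}$ and $|\beta|\le2^{-\rho/3}$. Then $qv_{\mathfrak m}\in\mathcal V$ and $\beta_{qv_{\mathfrak m}}=q\beta_{\mathfrak m}$. By (5.1), the nonconstant coefficients at $\theta(z')$ are
$$b_{\mathfrak m}+2^{-u_{\mathfrak m}(z')}\gamma_{\mathfrak m}(1+O(2^{-\rho})).$$
Here $\gamma$ does not depend on $z'$, and each finite $u_{\mathfrak m}(z')$ is as in Lemma 5.2(a) with $B\lesssim\rho$.

Apply Proposition 3.1(a), then (2.4), then Lemma 5.1 with $s=\rho$. The main term is a fixed linear combination of the counts $\mathcal N_\rho$. By Lemma 5.2(b) it is a polynomial in $z'$. This proves (5.3).

Take $\epsilon_0=\delta/(4k)$ and $Y=2^{2\epsilon_0\rho}$. By (5.3), $|\pi(z')|\lesssim K+1$ whenever $z'\sim_\Lambda z$ and $|z'|\le Y$.

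The scales in $z$ may be much larger than $Y$, so we first replace them. Put $\Lambda^*=A_3(2^{\epsilon_0\rho}+\rho)$, and use Lemma 5.2(c) to choose $z^*\sim_{\Lambda^*}z$ of size $O(2^{\epsilon_0\rho})$. This leaves $n$ unchanged and alters only scales which exceed $\Lambda^*$ both before and after. No index $j$ in the box changes its pattern, so $\pi(z^*)=\pi(z)$.

Finally, choose $\bar z\sim_{A_0\Lambda}z$ of size $O(\rho)$. Lemma 5.2(d) gives
$$|\pi(z^*)-\pi(\bar z)|\lesssim(K+1)2^{-\epsilon_0\rho}.$$
By (5.3), the frequency $\theta(\bar z)$ and the box $[a,\bar n]$ complete the step. ∎

*Proof of Theorem 5.1 for $p=2$.* Use Proposition 5.1 with $a=0$ and $\rho_0=\lceil A\log M\rceil$. Estimate the compressed sum by (2.1). This gives
$$K\le C\rho_0^{k-1}+C(K+1)2^{-\epsilon_0\rho_0}.$$
Since $K$ is finite and $A$ is large, we conclude that
$$K\lesssim(\log M)^{k-1}.\tag{5.4}$$
∎

## 6. $\ell^p$ Boundedness

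We prove Theorem 5.1 by induction on $k$. The case $k=1$ is Theorem 2.1, so let $k\ge2$. As in [IW], we construct approximations with small $\ell^2$ error and slowly growing $\ell^p$ norm, and we replace Gauss sums by short averages.

Fix $\varepsilon>0$, on which constants may now depend. For large $s$, let $\rho_0$ be the least even integer with
$$\rho_0\ge A(\log M+2^{2\varepsilon s}).$$

**Proposition 6.1.** *There is $\eta>0$, independent of $\varepsilon$, with the following property. For every $n$ and every large $s$, there is a multiplier $B_s$ on $\mathcal T$ such that*
$$\|B_s\|_p\lesssim_ps^C\rho_0^{k-1}\qquad(1<p<\infty),\tag{6.1}$$
$$\sup_{\theta\in\mathcal T}|\mathcal H(\theta,[\rho_0,n])-B_s(\theta)|\lesssim\rho_0^{k-1}2^{-\eta s}.\tag{6.2}$$

### 6.1. Construction of $B_s$

We may assume that all $n_i\ge\rho_0$. Let $\mathcal F$ be the set in Theorem 2.2, and put $\psi(x)=\varphi(x)-\varphi(2x)$. For integers $u\ge\rho_0/2$ and real $\lambda$, define
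$$\Pi_{u,\lambda}(x)=\sum_{b\in\mathcal F}\psi(2^u(x-b))\,e(\lambda2^u(x-b)),\qquad\Pi_u=\Pi_{u,0},$$
$$\Pi_\infty=1_{\mathcal F},\qquad\Pi_*(x)=1-\sum_{b\in\mathcal F}\varphi(2^{\rho_0/2}(x-b)).$$
The functions $\Pi_u$, $\Pi_\infty$ and $\Pi_*$ are nonnegative and sum to $1$.

Let $\iota$ range over $\Sigma\times\Gamma$. A *cell* $\mathbf u=(u_\iota)$ assigns to each $\iota$ an integer $u_\iota\ge\rho_0/2$ or one of the symbols $\infty,*$. Put $\Pi_{\mathbf u}(\theta)=\prod_\iota\Pi_{u_\iota}(v_\iota\cdot\theta)$. If $\Pi_{\mathbf u}(\theta)\ne0$ and $u_\iota\ne*$, then
$$v_\iota\cdot\theta=b_\iota+2^{-u_\iota}\gamma_\iota,\qquad b_\iota\in\mathcal F,\quad\tfrac12\le|\gamma_\iota|\le2 .$$
Let $\Sigma(\mathbf u)$ be the set of $\sigma$ for which no $u_{\sigma,\mathfrak m}$ is $*$. For such $\sigma$, the vector $b_\sigma=(b_{\sigma,\mathfrak m})_{\mathfrak m}$ has denominator at most $\exp(|\Gamma|2^{\varepsilon s})\le2^{\rho_0/(8d)}$.

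Let $z$ consist of the integer entries of $\mathbf u$, together with $n$. Put $\Lambda=A_4\rho_0$, with $A_4$ large enough for Lemmas 5.2(b) and 5.3(b). For each cell, fix a vector
$$\bar z=(\bar u,\bar n)\sim_{A_0\Lambda}z,\qquad|\bar z|\lesssim\rho_0 .$$
This choice does not depend on $\theta$. Entries equal to $\infty$ are left unchanged.

Finally, let $V_\sigma(\theta)$ be the average of $e(\theta\cdot P_\sigma(t))$ over $t\in\{1,\dots,\lfloor2^{\rho_0/(4d)}\rfloor\}^k$. Define
$$B_s(\theta)=\sum_{\mathbf u}\Pi_{\mathbf u}(\theta)\sum_{\sigma\in\Sigma(\mathbf u)}\epsilon_\sigma V_\sigma(\theta)\sum_{r\not\equiv-\infty}\mathcal N_s(r,\bar u_\sigma,[\rho_0,\bar n])\,I_0(2^r\gamma_\sigma).$$

### 6.2. Proof of (6.1)

Let $|\lambda|\le2^{s+d}$. For every choice of signs, $\sum_u\pm\psi(2^ux)e(\lambda2^ux)$ is bounded. Its kernel satisfies Hörmander's condition with constant $O(\log(2+|\lambda|))=O(s)$. Theorem 2.2 and transference therefore give
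$$\Big\|\sum_u\pm\Pi_{u,\lambda}(v_\iota\cdot\theta)\Big\|_p\lesssim s^C .$$
The same bound holds for $\Pi_*$, and for $\Pi_\infty$ as a bounded pointwise limit. It also holds for $\sum\pm\tilde\Pi_u$, where $\tilde\Pi_u$ is formed from $\varphi(x/2)-\varphi(4x)$ in place of $\psi$. Note that $\Pi_{u,\lambda}=\Pi_{u,\lambda}\tilde\Pi_u$.

Apply Khintchine's inequality with an independent family of signs for each $\iota$. The square functions of the products $\prod_\iota\Pi_{u_\iota,\lambda_\iota}$ and $\prod_\iota\tilde\Pi_{u_\iota}$ then have norms $O(s^C)$ on every $\ell^p$, $1<p<\infty$. By duality and the Cauchy–Schwarz inequality,
$$\Big\|\sum_uc_u\prod_\iota\Pi_{u_\iota,\lambda_\iota}(v_\iota\cdot\theta)\Big\|_p\lesssim s^C\sup_u|c_u|\tag{6.3}$$
for fixed $|\lambda_\iota|\le2^{s+d}$. Here $\iota$ may range over any subset of $\Sigma\times\Gamma$.

In $B_s$, fix $\sigma$, fix one of the $O(s^{|\Gamma|})$ patterns $r$, and fix the positions of the symbols $*$ and $\infty$. We have
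$$I_0(2^r\gamma_\sigma)=\int_{\Delta_0}\prod_{\mathfrak m}e(2^{r_{\mathfrak m}}x^{\mathfrak m}\gamma_{\sigma,\mathfrak m})\frac{dx}{x_1\cdots x_k}.$$
For each $x$, the sum over cells has the form (6.3), multiplied by a fixed product of factors $\Pi_*$ and $\Pi_\infty$. Its coefficients are $O(\rho_0^{k-1})$ by Lemma 5.1. Since $\|V_\sigma\|_p\le1$, this proves (6.1). ∎

### 6.3. Proof of (6.2)

Fix $\theta\in\mathcal T$ and a cell with $\Pi_{\mathbf u}(\theta)\neq0$. Let $\mathcal V$ consist of $\mathcal R_0$ and the vectors $q_\iota v_\iota$ with $u_\iota\ne*$, where $q_\iota$ is the denominator of $b_\iota$. Give $q_\iota v_\iota$ the scale $u_\iota$ when this is finite. This family satisfies the hypotheses of Proposition 5.1.

For $z'=(u',n')\sim_\Lambda z$, put
$$\Phi(z')=\sum_{\sigma\in\Sigma(\mathbf u)}\epsilon_\sigma e(\theta\cdot P_\sigma(0))S(b_\sigma)\sum_{j\in[\rho_0,n']}I_j(2^{-u'_\sigma}\gamma_\sigma).$$
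We claim that if $\theta'\in\mathcal T$ satisfies (5.1) with $\rho=\rho_0$, then
$$\mathcal H(\theta',[\rho_0,n'])=\Phi(z')+O\big(|z'|^{k-1}2^{-\delta s}+|z'|^k2^{-\delta\rho_0}\big).\tag{6.4}$$

*Proof of (6.4).* For $\sigma\in\Sigma(\mathbf u)$, use Proposition 3.1(a) and (2.4).

For any other $\sigma$, some coordinate of $\alpha_\sigma(\theta')$ is at distance at least $2^{-\rho_0/2-1}$ from $\mathcal F$. Either Proposition 3.1(b) applies, or Proposition 3.1(a) applies with a reduced fraction $a/q$. If $q>2^s$, the main terms sum to $O(|z'|^{k-1}2^{-\delta s})$, by (2.2) and (2.3). If $q\le2^s$, the coordinates of $a/q$ lie in $\mathcal F$. Then $\|\beta\|_j\ge2^{\rho_0/2-1}$, and (2.2) applies. This proves (6.4).

Take $\eta=\delta/k$ and $Y=\rho_02^{\eta s}$. For $|z'|\le Y$, the error in (6.4) is $O(\rho_0^{k-1}2^{-\eta s})$, because $\rho_0\ge2^{2\varepsilon s}$.

By Lemma 5.3(b), every $z'\sim_\Lambda z$ has a corresponding $\theta'\in\mathcal T$. So (5.4) gives $|\Phi(z')|\lesssim\rho_0^{k-1}$ for $|z'|\le Y$. On this set, $\Phi$ differs from a polynomial of degree at most $k$ by $O(2^{-s})$. This follows from Lemmas 5.1 and 5.2(b), with $\rho_0$ in place of $s$. Lemma 5.2(d) now gives
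$$|\Phi(z')-\Phi(\bar z)|\lesssim\rho_0^{k-1}2^{-\eta s}\qquad\text{if }z'\sim_{A_0\Lambda}z\text{ and }|z'|\lesssim\rho_0 .$$
Proposition 5.1, with $A_1=A_0A_4$, supplies such a $z'$. Combining it with (6.4), we obtain
$$\mathcal H(\theta,[\rho_0,n])=\Phi(\bar z)+O(\rho_0^{k-1}2^{-\eta s}).$$

Splitting into residue classes shows that $V_\sigma(\theta)=e(\theta\cdot P_\sigma(0))S(b_\sigma)+O(2^{-\rho_0/(8d)})$ for $\sigma\in\Sigma(\mathbf u)$. Together with Lemma 5.1, this replaces $\Phi(\bar z)$ by the coefficient of $\Pi_{\mathbf u}(\theta)$ in $B_s(\theta)$, with an acceptable error. Summing against the partition of unity proves (6.2). ∎

### 6.4. Upper Bounds

*Proof of Theorem 5.1.* Split $[0,n]\setminus[\rho_0,n]$ into $k$ boxes, according to the first $i$ with $j_i<\rho_0$. In such a box, fix $|t_i|=\tau\le2^{\rho_0}$.

The mappings $P_\sigma|_{t_i=\pm\tau}$, with signs $\pm\epsilon_\sigma$, form a system of size $O(M\tau^d)$ in $k-1$ variables. This system is bounded, because its sums are $\tau$ times differences of two truncations of the original system. By induction, its norm is $O(\rho_0^{k-2})$. Summing with weights $1/\tau$, we see that $[0,n]\setminus[\rho_0,n]$ contributes a multiplier of norm $O(\rho_0^{k-1})$.

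Add this multiplier to $B_s$, and call the result $T_s$. Write $T=\mathcal H(\cdot,[0,n])$ and $L=(\log M)^{k-1}$. Since $\rho_0\lesssim2^{2\varepsilon s}\log M$, Proposition 6.1 gives
$$\|T-T_s\|_2\lesssim L2^{(2k\varepsilon-\eta)s},\qquad\|T_s\|_r\lesssim_rL2^{2k\varepsilon s}\quad(1<r<\infty).$$
Let $p>2$, and write $1/p=\vartheta/2+(1-\vartheta)/(2p)$. Interpolation gives
$$\|T_{s+1}-T_s\|_p\lesssim L2^{(2k\varepsilon-\vartheta\eta)s}.$$
Choose $\varepsilon<\vartheta\eta/(2k)$ and sum in $s$. The range $p<2$ follows by duality. ∎

The upper bound in Main Theorem 3 is the case $|\Sigma|=1$, $\mathcal R_0=\emptyset$.

*Upper bounds in Main Theorem 1.* The bound $1+\log\min\{N_1,N_2\}$ is (2.1). Suppose that the height is finite. Consider the system formed by the mapping $t\mapsto(t^{\mathfrak m})_{\mathfrak m\in\Gamma}$ and the set $\mathcal R_0$ of Proposition 4.3. That proposition shows that the system is bounded. By Theorem 5.1, its norm on $\ell^p(\mathbb Z^\Gamma/\langle\mathcal R_0\rangle)$ is $O(1+\log\operatorname{ht}(P))$.

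Transference by $\mathbf e_{\mathfrak m}\mapsto c_{\mathfrak m}$ gives the upper bound in (1.5). Every certificate vanishes at the exponents $(1,0)$ and $(0,1)$, so $P$ and its graph have the same certificates. This gives the upper bound in (1.4) for finite $N$. For infinite sides, the operator is defined on finitely supported functions, and the bound follows from Fatou's lemma. ∎

## 7. Necessity

### 7.1. Lower Bounds in Main Theorem 1

The kernel of $\mathbf H_N^{(t,P)}$ takes the value $1$, so its norm is at least $1$. We may therefore fix a large finite $X\le\min\{N_1,N_2,\operatorname{ht}(P)\}$. Let $\mathcal R$ be the group of all relations, and put $D=|\Gamma|$. We claim that
$$|H_{N'}(\theta)|\gtrsim\log X\qquad\text{for some }\theta\in\mathcal R^\perp\text{ and some }N'\text{ with }N_1',N_2'\le X/2.\tag{7.1}$$

*Proof of (7.1).* Some pair $(\mathfrak m,w)$ has no certificate of size less than $X$. We may take $w$ from a fixed finite set of integer vectors, one for each ordering of $\Gamma$.

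Let $V(T)$ be the real span of the relations of size at most $T$. The spaces $V(X^{A^{-i}})$, $0\le i\le D+1$, are nested, so two consecutive ones agree. Thus there is $T$ with
$$V:=V(T)=V(T^A),\qquad T^A\le X,\qquad\log T\approx\log X.$$

Suppose that $\mathbf e_{\mathfrak m}$ were in the span of $V$ and the $\mathbf e_{\mathfrak n}$ with $w\cdot\mathfrak n>w\cdot\mathfrak m$. Clearing denominators by Cramer's rule would give a certificate of size $O(T^D)<X$, which is impossible. Hence, again by Cramer's rule, there is $\gamma\in\mathbb R^\Gamma$ with
$$\gamma\perp V,\qquad\gamma_{\mathfrak m}=1,\qquad\gamma_{\mathfrak n}=0\ \text{ if }w\cdot\mathfrak n>w\cdot\mathfrak m,\qquad|\gamma|\le T^{D+1}.$$
Put $Y=T^{4D+4}$, $N_i'=Y^{w_i}$ and $\lambda=Y^{1/2-w\cdot\mathfrak m}$. If $A$ is large, then $N_i'\le T^{A/(4d)}\le X/2$.

We next approximate $\lambda\gamma$ by a point of $\mathcal R^\perp$. Let $F(\theta)=\sum_{v\in\mathbb Z^\Gamma}e(v\cdot\theta)\prod_{\mathfrak n}\varphi(2v_{\mathfrak n}/T^A)$. Every relation of size at most $T^A$ is orthogonal to $\gamma$. Therefore the mean of $F(\theta-\lambda\gamma)$ over $\mathcal R^\perp/\mathbb Z^\Gamma$ is
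$$\sum_{v\in\mathcal R}\prod_{\mathfrak n}\varphi(2v_{\mathfrak n}/T^A)\ge1 .$$
By Poisson summation, $|F|\le1/2$ at distance greater than $T^{-A/2}$ from $\mathbb Z^\Gamma$. So some $\theta\in\mathcal R^\perp$ satisfies $|\theta-\lambda\gamma|\le T^{-A/2}$.

If $w\cdot\mathfrak n<w\cdot\mathfrak m$, the difference is at least $1$. For $t\in R(N')$, it follows that
$$|Q_\theta(t)-\lambda t^{\mathfrak m}|\lesssim T^{-A/4}+Y^{-1/4}.$$
Hence $H_{N'}(\theta)=H_{N'}(\lambda\mathbf e_{\mathfrak m})+O(1)$.

Apply (1.6) to $\lambda\mathbf e_{\mathfrak m}$, and write $\mathfrak m=r\mathfrak p$ with $\mathfrak p$ primitive. The fraction $0/1$ has $S=1$ and $h_{\mathfrak p}=\pi i/r$. Its edge joins the points
$$\Big(w_1-\frac1{2m_1},\,w_2\Big)\log Y\qquad\text{and}\qquad\Big(w_1,\,w_2-\frac1{2m_2}\Big)\log Y,$$
so $L_{\mathfrak p}\approx\log Y$. Every other fraction in $\mathcal A(\lambda\mathbf e_{\mathfrak m})$ has $q\ge1/(2\lambda)$. These contribute $O(\lambda^\delta\log Y)=O(1)$, by (2.2) and (4.1). This proves (7.1). ∎

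The $\ell^p$ norm of a convolution operator dominates its $\ell^2$ norm. The coefficients of $P$ generate a copy of $\mathbb Z^\Gamma/\mathcal R$. So (7.1) gives the lower bound in (1.5).

For (1.4), insert the factor $\varphi(t_1/N_1')\varphi(t_2/N_2')$ into $\mathbf H_N^{(t,P)}$. By Fourier inversion, the new operator is an integral of conjugates of $\mathbf H_N^{(t,P)}$ by modulations in $\mathbb Z^2$, against a measure of bounded mass. Its norm is therefore $O(\|\mathbf H_N^{(t,P)}\|_{\ell^p\to\ell^p})$.

One value of its multiplier is the smoothly truncated sum with phase $Q_\theta$. This differs from $H_{N'}(\theta)$ only on the strips $N_i'<|t_i|\le2N_i'$. Each strip contributes $O(1)$, by (1.1) and partial summation in the other variable. This completes the proof of **Main Theorem 1**. ∎

### 7.2. Sharpness in Main Theorem 3

Let $P=Mu^2+u$, where $u=t_1\cdots t_k$ and $M$ is a large integer. We first show that its multipliers are bounded. It suffices to prove that the $j$-th dyadic piece is $O(2^{-c|j|})$ when $|j|\ge C\log M$, uniformly in the frequency $\xi$ and in $\nu$.

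By pigeonholing, there is $\rho\approx|j|$ such that each $j_i$ is either at least $\rho$ or at most $\rho/A$, with at least one index of the first kind. Freeze the variables of the second kind, and let $b$ be their product. Let $u'$ be the product of the remaining variables. The phase is $\alpha_1u'+\alpha_2u'^2$, where $\alpha_2=Mb\alpha_1$.

By Proposition 3.1, we need only treat $\alpha=a/q+\beta$ with $q\le2^{\rho/8}$ and $|\beta|\le2^{-\rho/4}$. The other coordinates of $\beta$ then vanish. The number $\beta_2-Mb\beta_1\in q^{-1}\mathbb Z$ has modulus less than $1/q$, so it is zero. In particular $|\beta_1|\le|\beta_2|$.

Let $U\gtrsim2^\rho$ be the size of $u'$ on the block. The corresponding integral vanishes when $\beta_1=0$. By (2.2), it is therefore
$$O\big(\min\{|\beta_1|U,\ (|\beta_2|U^2)^{-\delta}\}\big)=O(U^{-\delta/2}).$$
This proves boundedness.

Now take $\xi=1/M$. The multiplier becomes
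$$2^ki\sum_{1\le t_i\le N_i}\frac{\sin(2\pi u/M)}{u}.$$
Choose $N_2=\dots=N_k=(M/4)^{1/(k-1)}$, and let $N_1\to\infty$. For $b=t_2\cdots t_k\le M/4$ we have
$$\sum_{t_1\ge1}\frac{\sin(2\pi bt_1/M)}{t_1}=\pi\Big(\frac12-\frac bM\Big)\ge\frac\pi4 .$$
Summing over $t_2,\dots,t_k$ with weight $1/b$ gives a lower bound $c(\log M)^{k-1}$. This completes the proof of **Main Theorem 3**. ∎
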